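\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Exact Ginzburg-Landau minimizers on spheres]{Exact Ginzburg-Landau minimizers on spheres with and without conical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every $\e$, the minimizers of the Ginzburg-Landau energy of tangent vector fields on the round sphere and on spherical spindles. When nonzero, they are axially symmetric, have exactly two antipodal vortices, and are unique up to symmetries. They are also the only minimizers of the energy per unit area when the surface varies over all spheres with curvature at least one and conical points of angle less than $2\pi$. For small $\e$ we obtain corresponding results on prolate surfaces. The proofs rest on a vortex ball construction that loses no energy.
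\end{abstract}

\maketitle

\section{Introduction}

An ordered film on a closed surface of genus zero must contain defects, and a basic question is how the geometry decides where they go. For tangent vector fields this question is usually posed through a Ginzburg-Landau energy and answered in the limit of vanishing core size $\e$, where the vortices minimize a renormalized energy as in \cite{BBH}. This was carried out on smooth closed surfaces by Ignat and Jerrard \cite{IJ}. Cofoid, Golovaty, Sandier and Sternberg \cite{CGSS} treated a circular cone, on which one vortex always sits at the tip. On the round sphere the renormalized energy selects two antipodal points, a configuration long familiar in physics \cite{LP}.

Such results do not identify the minimizer for any given $\e$, and they do not apply when the cores are comparable in size to the surface. We have two aims: (1) to find the minimizers exactly, for every $\e$, and (2) to give a sharp comparison, again for every $\e$, between the energies on different surfaces, singular ones included.

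By a \emph{conical sphere} $S$ we mean an oriented two-sphere with a metric $g$ that is smooth outside a finite, possibly empty, set $P$ of tips. Near each tip we require that, in a suitable chart,
\begin{equation}\label{tip}
g=e^{2w}|x|^{2\beta-2}|dx|^2,\qquad 0<\beta<1,\quad w\ \text{continuous}.
\end{equation}
The cone angle $2\pi\beta$ may vary from tip to tip. We write $K$ for the Gauss curvature on $S\setminus P$, $|S|$ for the area and $D$ for the covariant derivative. The space $H^1(S;TS)$ consists of the fields in $H^1_{\rm loc}(S\setminus P)$ with $|u|,|Du|\in L^2(S)$, and on it we consider
\begin{equation}\label{GL}
E_\e(u,S):=\int_S\frac12|Du|^2+\frac1{4\e^2}(1-|u|^2)^2\,dS .
\end{equation}
The basic examples are the \emph{spindles} $\Sph_\beta$, $0<\beta\le1$, with metric $dr^2+\beta^2\sin^2r\,d\theta^2$. Thus $\Sph_1=\Sph$ is the unit sphere. Let $N=\partial_r$, and let $f_\e\ge0$ be the profile that minimizes the energy among fields of the form $f(r)N$. It is independent of $\beta$, and it is nonzero exactly when $\e<1$.

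Our main result, Theorem \ref{thm:main}, states that for every $\e\in(0,1)$, every conical sphere with $K\ge1$ and every $u\in H^1(S;TS)$,
\begin{equation}\label{main}
\frac{E_\e(u,S)}{|S|}\ \ge\ \frac{E_\e(f_\e N,\Sph)}{4\pi}.
\end{equation}
Equality holds if and only if, up to an isometry, $S$ is a spindle and $u$ is $f_\e N$ rotated by a constant angle. In particular, these are all the minimizers on the round sphere and on each spindle. The inequality is a nonlinear counterpart, for vector fields, of the Lichnerowicz--Obata theorem. In Theorem \ref{thm:prolate} we treat, for small $\e$, symmetric surfaces of revolution whose curvature increases from the equator to the poles, with or without tips there. The minimizers are again exactly symmetric, and in the smooth case every other surface with the same distribution of curvature has larger energy.

The earlier exact symmetry results known to us concern a single vortex in a flat domain. Mironescu \cite{Mi} treated the plane, and Pacard and Rivi\`ere \cite{PR} the disc for small $\e$. The disc for every $\e$, a long-standing problem from \cite{BBH}, was settled recently by Chen, Liu, Wei and Yang \cite{CLWY}, and balls of any dimension by Ignat and Nguyen \cite{IN}. See \cite{LZ} for stable planar solutions. Closest in spirit to our argument is Murakami's work \cite{Mu} on the planar magnetic vortex of degree one. It rearranges the modulus, and it also uses a calibrated distance function and a reduction from many zeros to one. On the sphere there are two vortices, and their relative position cannot be normalized by a symmetry.

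Section 2 contains the notation and the equations for the symmetric profile. In Section 3 we prove a sharp version of the vortex ball lower bound of Jerrard \cite{Je} and Sandier \cite{Sa}. The balls are geodesic balls of the metric $|u|^2g$, and they are allowed to overlap instead of being merged. The length of their boundary is controlled by an inequality of Fiala \cite{Fi} and Hartman \cite{Ha}. Each ball starts to grow at its own time, and these times are chosen so that every cluster has positive degree. The resulting bound is exact provided the profile satisfies certain differential inequalities, which we verify in Section 4. In Section 5 we analyze the case of equality and prove the main theorems.

All tips in our minimizers carry degree one. The symmetry of the degree-zero tip core conjectured in \cite{CGSS} is not addressed here.

\section{Preliminaries}

It is convenient to set $\lambda=\e^{-2}$ and to replace $u$ by $u/\e$. Then $E_\e$ becomes $\e^2E$, where
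\[
E(u,S):=\int_Se\,dS,\qquad e:=\frac12|Du|^2+\frac14(\lambda-|u|^2)^2 .
\]
All proofs use this normalization. We write $\rho=|u|$ and $s=|u|^2$. Truncating $u$ at modulus $\sqrt\lambda$ strictly lowers the energy, unless $s\le\lambda$ already.

Let $i$ be the rotation by $\pi/2$ in the tangent planes. The current and the Jacobian of $u$ are $j:=\ip{iu}{Du}$ and $J:=\ip{iD_nu}{D_{in}u}$, where $n$ is any unit vector. Suppose that $S$ and $u$ are smooth and that $u$ has nondegenerate zeros $x_1,\dots,x_m$ of degrees $d_k=\pm1$. We will use the standard identities (cf.\ \cite{IJ})
\begin{equation}\label{curl}
dj=(2J-Ks)\,dS,\qquad d\Big(\frac js\Big)=2\pi\sum_kd_k\delta_{x_k}-K\,dS,
\end{equation}
along with $\sum_kd_k=2$ and $\int_SK\,dS=4\pi$.

\begin{Def}
A \emph{prolate surface} is a smooth sphere $\Sigma$ with metric
\[
dr^2+b(r)^2d\theta^2,\qquad 0\le r\le2\ell,\quad b(2\ell-r)=b(r),
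\]
whose curvature $K_0=-b''/b$ is positive and nonincreasing on $[0,\ell]$. For $0<\beta\le1$, we denote by $\Sigma_\beta$ the surface with metric $dr^2+\beta^2b^2d\theta^2$.
\end{Def}

The unit sphere and all prolate spheroids are examples. We have $b'(0)=1$, $b'(\ell)=0$ and $|b'|\le1$. The function $\kappa:=b'/b$ satisfies $\kappa'=-\kappa^2-K_0$.

The energy of $f(r)N$, with $f\ge0$, is a strictly convex function of $f^2$. There is therefore a unique minimizing profile $f=f_\e/\e$, and it is even about $\ell$. We assume that $f\not\equiv0$. This holds for small $\e$, and on $\Sph$ it holds for all $\e<1$, as one sees by testing with a small multiple of $\sin r$. Then $f>0$ on $(0,2\ell)$ and
\begin{equation}\label{ode}
f''+\kappa f'-\kappa^2f+Vf=0,\qquad V:=\lambda-f^2 .
\end{equation}
The field $u_*:=fN$ solves the Ginzburg-Landau equation on $\Sigma$. Hence it is smooth, $f'(0)>0$, and $V>0$ by the maximum principle.

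We also have $f'>0$ on $[0,\ell)$. Indeed, $(bf')'=bf(\kappa^2+f^2-\lambda)$. At a first zero of $f'$ in $(0,\ell)$ we would have $\kappa^2+f^2\le\lambda$. From there on both $\kappa^2+f^2$ and $bf'$ would decrease strictly, contradicting $f'(\ell)=0$.

On $[0,\ell]$ we introduce
\[
p:=f',\qquad q:=\kappa f,\qquad \gamma:=\frac{f^2}{b^2},\qquad y:=\frac pq,\qquad Z:=\kappa^2(1-y).
\]
By \eqref{ode},
\begin{equation}\label{pq}
\begin{gathered}
p'=f(Z-V),\qquad q'=-f(Z+K_0),\qquad (b'\gamma)'=-b\gamma(K_0+2Z),\\
\kappa y'=(1+y)Z+yK_0-V .
\end{gathered}
\end{equation}
Note that $y(0)=1$ and $y(\ell)=V(\ell)/K_0(\ell)$, so that $y>0$ on $[0,\ell]$. Next we set
\begin{equation}\label{zdef}
z(r):=\frac1{b'\gamma}\int_r^\ell(1+y)Z\gamma b=\frac{b}{fq}\int_r^\ell\frac{q^2-p^2}{b},\qquad a:=y-z .
\end{equation}
These functions solve
\begin{equation}\label{za}
\kappa z'=(K_0+2Z)z-(1+y)Z,\qquad \kappa a'=2(1+a)Z+aK_0-V .
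\end{equation}
Each of $\gamma,y,Z,z,a$ is smooth on $[0,\ell]$ and even about both endpoints.

\begin{Def}\label{def:adm}
The profile $f$ is \emph{admissible} if $y\le1$ and $z<1$ on $[0,\ell]$, and there is $\Lambda\in[0,2)$ such that
\begin{equation}\label{adm}
|K_0'|\le\Lambda fq(1-z)\qquad\text{and}\qquad (a'/f)^2<(2-\Lambda)(1-a^2)\qquad\text{on }[0,\ell].
\end{equation}
\end{Def}

\begin{Lem}\label{lem:signs}
If $f$ is admissible, then $z\ge0$ and $V\ge aK_0$.
\end{Lem}

\begin{proof}
Since $Z\ge0$, we have $z\ge0$, and hence $|K_0'|\le2fq$. By \eqref{pq},
\[
(Vq-K_0p)'=-p(2fq+K_0')-(V+K_0)fZ\le0 .
\]
As $Vq-K_0p$ vanishes at $\ell$, it is nonnegative. Thus $V\ge yK_0\ge aK_0$.
\end{proof}

\section{Lower Bound for $E(\cdot,S)$}

In this section we fix a prolate surface with an admissible profile. We use the variable $t=\int_0^rf$, which is the distance from the pole in the metric $|u_*|^2g$, and we denote by $T$ its value at $r=\ell$. Functions of $r\in[0,\ell]$ are regarded as functions of $t\ge0$, with the convention that $r=\ell$ for $t\ge T$. A subscript $t$ denotes the derivative in this variable, so that $a_t=a'/f$. Define
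\[
A:=p-aq=zq,\qquad B:=q-ap-\tfrac12a'f .
\]
From \eqref{pq}, \eqref{za} and Lemma \ref{lem:signs},
\begin{equation}\label{AB}
A\ge0,\qquad A_t=-(1+a)Z,\qquad B-A=\frac{f}{2\kappa}(V-aK_0)\ge0 .
\end{equation}
The functions $A,B,A_t,a_t$ are continuous on $[0,\infty)$ and vanish for $t\ge T$. We also define
\[
M(s,t):=\frac12a(t)s+\int_0^t(B-A)\,d\tau,\qquad M_0:=M(f^2,t),
\]
and $e_0:=\frac14V^2+\frac12(q^2-p^2)-pq+aq^2$. Differentiating and using \eqref{pq} and \eqref{za}, we find
\begin{equation}\label{M0}
M_0'=f(q-p+aq)=fq(1-z),\qquad e_0'=-K_0M_0' .
\end{equation}
Since $M_0$ is strictly increasing in $r$, there is a function $F$ on its range with
\[
F(M_0)=-e_0,\qquad F'(M_0)=K_0 .
\]
We extend $F$ to $\R$ by its tangent lines at the endpoints. Then $F$ is concave, and by \eqref{adm} its derivative is $\Lambda$-Lipschitz.

\begin{Thm}\label{thm:LB}
There is $c>0$ with the following property. Let $S$ be any smooth sphere, let $u$ be a smooth field on $S$ with nondegenerate zeros, and let $\eta>0$. Then there are a Lipschitz function $t:S\to[0,\infty)$ and a measurable unit field $n$ such that
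\begin{equation}\label{LB}
E(u,S)+\eta\ \ge\ \int_S\big(KM-F(M)\big)\,dS+c\int_S\calR\,dS,
\end{equation}
where $M=M(s,t)$ and
\begin{equation}\label{R}
\calR:=\Big|D_nu-p(t)\frac u\rho\Big|^2+\Big|D_{in}u-q(t)\frac{iu}\rho\Big|^2+\big(s-f(t)^2\big)^2 .
\end{equation}
Moreover,
\begin{equation}\label{exact}
E(u_*,\Sigma)=\int_\Sigma\big(K_0M_0-F(M_0)\big)\,dS .
\end{equation}
\end{Thm}

The function $t$ will be the time at which a growing family of balls reaches a given point. We first describe the growth for an arbitrary smooth metric $\tilde g$ on $S$. The starting times are chosen by a linear program, as in the duality for minimal connections of \cite{BCL}. The construction is also related to the moat growing of \cite{GW}.

\begin{Lem}[Ball growth]\label{lem:growth}
There are $t_1,\dots,t_m\ge0$ such that the function
\[
t(x):=\min_k\big(t_k+\dist_{\tilde g}(x,x_k)\big)
\]
has the following properties for every $\tau>0$. The zeros in each component of $\Omega_\tau:=\{t<\tau\}$ have total degree at least $1$. The total degree $d(\tau)$ of all the zeros in $\Omega_\tau$ is at least $2$.
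\end{Lem}

\begin{proof}
Minimize $\sum d_kt_k$ under the constraints $t_k\ge0$ and $t_k-t_l\le\dist_{\tilde g}(x_k,x_l)$. Since $\sum d_k=2$, the minimizers form a nonempty compact set. Choose one for which $\sum t_k$ is largest. The constraints give $t(x_k)=t_k$, and $\Omega_\tau$ is the union of the open balls with centers $x_k$ and radii $\tau-t_k>0$.

A component $U$ of $\Omega_\tau$ contains at least one zero. If $x_k\in U$ and $t_k-t_l=\dist_{\tilde g}(x_k,x_l)$, then $x_k$ lies in the ball about $x_l$, and so $x_l\in U$. We may therefore increase all $t_k$ with $x_k\in U$ by the same small amount without violating a constraint. If the total degree in $U$ were nonpositive, this would contradict our choice.

We may also decrease all $t_k\ge\tau$ by the same small amount. Minimality gives $\sum_{t_k\ge\tau}d_k\le0$, that is, $d(\tau)\ge2$.
\end{proof}

The next lemma is the Fiala--Hartman inequality \cite{Fi,Ha}. Since we need it for several centers with different starting times, we include the argument.

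\begin{Lem}\label{lem:FH}
Let $\tilde K$ and $d\tilde S$ be the curvature and the area element of $\tilde g$. Then
\[
-\int_SA_t(t)\,d\tilde S\le\int_0^\infty A(\tau)\Big(2\pi d(\tau)-\int_{\Omega_\tau}\tilde K\,d\tilde S\Big)d\tau .
\]
\end{Lem}

\begin{proof}
In the formula for $t$ we may omit every center $x_k$ such that $t_k=t_l+\dist_{\tilde g}(x_k,x_l)$ for some $l\ne k$. For a unit vector $v$ at a remaining center $x_k$, put $\Phi(\tau,v)=\exp_{x_k}((\tau-t_k)v)$, and let $H(\tau,v)$ be the Jacobian of $\Phi$. The equality $t(\Phi(\tau,v))=\tau$ holds on an interval $[t_k,\tau_v]$, and we call this part of the geodesic a ray. Every point is reached by a ray. No ray passes through another center, so distinct rays reaching the same point do so with distinct directions. Hence almost every point is reached by just one ray, and
\[
L(\tau):=\sum_k\int_{\{v:\ t_k<\tau\le\tau_v\}}H(\tau,v)\,dv
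\]
is the density of the image of $d\tilde S$ under $t$.

Along a ray, $H$ starts from zero, stays nonnegative and has bounded derivative. Thus $L(0+)=0$, and $L(\tau)-C\tau$ is nonincreasing for some $C$. The singular part of $dL$ is therefore nonpositive, and after an integration by parts it suffices to prove
\begin{equation}\label{Lprime}
L'(\tau)\le2\pi d(\tau)-\int_{\Omega_\tau}\tilde K\,d\tilde S\qquad\text{for a.e. }\tau>0 .
\end{equation}
Both sides vanish for $\tau>\max t$. Among the smaller times we discard the $t_k$ and the following three null sets.

(a) \emph{Times at which $H=0$ on some ray $v$.} The first conjugate time $\tau^*$ is a smooth function near $v$. Suppose its derivative at $v$ is nonzero. The curve $v'\mapsto\Phi(\tau^*(v'),v')$ is tangent to the geodesics, and $\tau^*$ is its arclength. Following a neighboring geodesic and then this curve, we get a second shortest path to the endpoint of the ray, with the same final direction. This is impossible. So these times are critical values of $\tau^*$, and Sard's theorem applies.

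Wherever $H\ne0$, the first component of a local inverse of $\Phi$ is a smooth function with unit gradient. We call it a branch. Countably many branches cover all cases, and $t$ is less than or equal to each of them.

(b) \emph{Other times at which two rays meet head on.} Then $2\tau$ is a critical value of the sum of two branches.

(c) \emph{Other times at which three rays meet.} Three distinct unit vectors are affinely independent. The meeting point is thus isolated among the points where the three branches agree, and there are only countably many such times.

Let $\tau$ be any remaining time. By compactness of the set of rays, near each point of $\{t=\tau\}$ the function $t$ is either one branch or the minimum of two branches with independent gradients. For times near $\tau$, the boundary $\partial\Omega_\tau$ therefore consists of finitely many piecewise smooth closed curves of total length $L$, moving with unit normal speed. Their corners have interior angles $\pi+\omega_l$ with $0<\omega_l<\pi$. The first variation formula and the Gauss--Bonnet theorem give
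\[
L'(\tau)=\int_{\partial\Omega_\tau}k_{\tilde g}-\sum_l2\tan\frac{\omega_l}2\le\int_{\partial\Omega_\tau}k_{\tilde g}-\sum_l\omega_l=2\pi\chi(\Omega_\tau)-\int_{\Omega_\tau}\tilde K\,d\tilde S ,
\]
where $k_{\tilde g}$ is the geodesic curvature. Each component has Euler characteristic at most $1$ and degree at least $1$. Hence $\chi(\Omega_\tau)\le d(\tau)$, which proves \eqref{Lprime}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LB}]
For $\delta>0$ let $\rho_\delta=\sqrt{s+\delta^2}$, and apply the two lemmas to $\tilde g=\rho_\delta^2g$. Then $\nabla t=\rho_\delta n$ almost everywhere, with $|n|=1$. Write
\[
D_nu=(X+iY^\perp)\frac u\rho,\qquad D_{in}u=(X^\perp+iY)\frac u\rho
\]
with real coefficients. Thus $X=\partial_n\rho$, $j(in)=\rho Y$ and $J=XY-X^\perp Y^\perp$. With all coefficients evaluated at $t(x)$, set
\[
G:=aJ+AX+\big(B+\tfrac12a_ts\big)Y+A_ts .
\]

\smallskip\noindent\emph{Step 1: the integral of $G$.} Let $h(\tau)=2\pi d(\tau)-\int_{\Omega_\tau}K\,dS$. Testing the two identities in \eqref{curl} with $\frac12a(t)$ and $\int_t^\infty B$ respectively, we get
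\begin{align}
\int_S\big(aJ+\tfrac12a_t\rho_\delta\rho Y\big)\,dS&=\int_S\tfrac12asK\,dS,\label{I1}\\
\int_SB\frac{\rho_\delta}\rho Y\,dS&=\int_0^\infty Bh\,d\tau .\label{I2}
\end{align}
Next, $\tilde K\,d\tilde S=(K-\Delta\log\rho_\delta)\,dS$, and
\[
\int_0^\infty A(\tau)\int_{\Omega_\tau}\Delta\log\rho_\delta\,dS\,d\tau=\int_SA\,\nabla t\cdot\nabla\log\rho_\delta\,dS=\int_SA\frac\rho{\rho_\delta}X\,dS .
\]
Lemma \ref{lem:FH} therefore reads
\begin{equation}\label{I3}
\int_S\Big(A_t\rho_\delta^2+A\frac\rho{\rho_\delta}X\Big)dS\ge-\int_0^\infty Ah\,d\tau .
\end{equation}
We have $0\le\rho_\delta-\rho\le\delta$ and $1/\rho\in L^1(S)$. Replacing $\rho_\delta$ by $\rho$ in \eqref{I1}--\eqref{I3} thus produces errors $O(\delta)$, uniformly in $t$ and $n$. Since $d(\tau)\ge2$, we also have $h(\tau)\ge\int_{\{t\ge\tau\}}K\,dS$. Adding the three relations and using $B\ge A$, we obtain for small $\delta$
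\begin{equation}\label{Gint}
\eta+\int_SG\,dS\ge\int_SK\Big(\frac12as+\int_0^t(B-A)\,d\tau\Big)dS=\int_SKM\,dS .
\end{equation}

\smallskip\noindent\emph{Step 2: a pointwise bound.} For fixed $t$, the difference $e-G$ is a quadratic polynomial in $(X,Y,X^\perp,Y^\perp,s)$. We expand it at $(p,q,0,0,f^2)$. Its value there is $e_0$, because $Zf^2=q^2-pq$. Its first four partial derivatives vanish by the definition of $A$ and $B$. By \eqref{za} and \eqref{AB}, the fifth is
\[
-\tfrac12V-\tfrac12\kappa a'-A_t=-\tfrac12aK_0 .
\]
With $\tilde X=X-p$, $\tilde Y=Y-q$ and $\tilde s=s-f^2$, we have $M-M_0=\frac12a\tilde s$, and so
\begin{align*}
e-G={}&e_0-K_0(M-M_0)+\tfrac12(X^\perp)^2+\tfrac12(Y^\perp)^2+aX^\perp Y^\perp\\
&+\tfrac12(\tilde X-a\tilde Y)^2+\tfrac12(1-a^2)\tilde Y^2-\tfrac12a_t\tilde s\tilde Y+\tfrac14\tilde s^2 .
\end{align*}
By \eqref{adm} we have $|a|<1$, so the properties of $F$ give
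\[
e_0-K_0(M-M_0)\ge-F(M)-\tfrac\Lambda8\tilde s^2 .
\]
The second inequality in \eqref{adm} says exactly that the form
\[
\tfrac12(1-a^2)\tilde Y^2-\tfrac12a_t\tilde s\tilde Y+\tfrac{2-\Lambda}8\tilde s^2
\]
is positive definite. By compactness of $[0,\ell]$, we conclude that $e-G\ge-F(M)+c\calR$. Together with \eqref{Gint} this proves \eqref{LB}.

\smallskip\noindent\emph{Step 3: the symmetric field.} On the upper half of $\Sigma$ take $u=u_*$, $t=\int_0^rf$ and $n=N$. Then $e-G=-F(M_0)$ and $G=q^2+Ap+A_tf^2$. By \eqref{M0},
\[
b\,(G-K_0M_0)=(bAf+b'M_0)' .
\]
The function in parentheses on the right vanishes at $0$ and at $\ell$. This gives \eqref{exact}.
\end{proof}

\section{Admissibility of the profile}

\subsection{The round sphere, for every $\e$}

Let $\Sigma=\Sph$ and $\lambda>1$. We use the variable $\sigma=\cos^2r$, write $\xi=1-\sigma$, and denote $d/d\sigma$ by a dot. By their parity, $\gamma,y,z$ are smooth functions of $\sigma\in[0,1]$. With $\zeta:=\dot\gamma/\gamma$ we have
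\[
f^2=\xi\gamma,\qquad y=1-\xi\zeta,\qquad Z=\sigma\zeta,\qquad \dot V=\gamma y,\qquad \dot y=\zeta-\xi\dot\zeta,\qquad\kappa^2=\sigma/\xi .
\]
Since $\kappa\,d/dr=-2\sigma\,d/d\sigma$, the last equation in \eqref{pq} becomes
\begin{equation}\label{ric}
2\sigma\dot y+y+(1+y)\sigma\zeta=V .
\end{equation}
Its derivative can be written in either of the forms
\begin{align}
2\sigma\ddot y+(3-2\kappa^2y)\dot y&=\gamma y-(1+y)\zeta/\xi,\label{y2}\\
2\sigma\xi\ddot\zeta+\big(3\xi-2\sigma(2+y)\big)\dot\zeta&=\zeta(3+2y+\zeta)-\gamma y .\label{zeta2}
\end{align}

We first note that $\zeta>0$, and hence $0<y\le1$. Indeed, \eqref{ode} gives $(b^3(f/b)')'=-(V-1)b^2f$. The function $b^3(f/b)'$ vanishes at $r=0$ and $r=\pi/2$, and $V$ is strictly decreasing in $r$. So $V-1$ changes sign once, and $(f/b)'<0$ on $(0,\pi/2)$. At the endpoints, \eqref{ric} gives $\zeta=1-V>0$ for $\sigma=0$ and $\zeta=(\lambda-1)/4$ for $\sigma=1$.

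For estimates of a similar kind on the Euclidean profile, including the analogue of (iv) below, see \cite[Section 3]{IN}.

\begin{Lem}\label{lem:ode}
On $[0,1]$ we have:
\begin{enumerate}[\quad\rm(i)]
\item $\dot\zeta\ge0$;
\item $\frac12y\zeta\le\dot y\le\zeta$;
\item $6\zeta+8\sigma\dot\zeta<(1+y)\gamma$;
\item $y\ge V/\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use the following observation twice. Suppose that $2\sigma\xi\dot\psi+h\psi=Q$ on $[0,1]$, with $h(0)>0>h(1)$. If $(\sigma_1,\sigma_2)$ is a maximal interval on which $\psi<0$, then
\begin{equation}\label{sign}
Q(\sigma_1)\le0\le Q(\sigma_2).
\end{equation}
At an interior endpoint this follows from $\psi=0$ and the sign of $\dot\psi$. At $0$ or $1$ it follows from $Q=h\psi$.

(i) On an interval where $\dot\zeta<0$, both $\gamma$ and $y$ increase while $\zeta$ decreases. The ratio $\gamma y/(\zeta(3+2y+\zeta))$ is then strictly increasing. This contradicts \eqref{sign} for equation \eqref{zeta2}.

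(ii) The upper bound is (i). For $\psi=\dot y-\frac12y\zeta$, equation \eqref{y2} gives
\[
2\sigma\xi\dot\psi+\big(3\xi+\sigma(1-4y)\big)\psi=f^2y-\zeta H,\qquad H:=1+\tfrac52y-2\sigma y^2\ge1+2\xi y^2 .
\]
We compute
\[
\xi\frac d{d\sigma}\log\frac{f^2y}{\zeta H}=-(1+y)+\frac{\dot y}\zeta+\frac{(1+2\sigma y^2)\,\xi\dot y/y+2\xi y^2}{H}.
\]
Where $\psi<0$ we have $\dot y/\zeta<y/2$ and $\xi\dot y/y\le(1-y)/2$. Since $(1+2y^2)(1-y)<2$, the last fraction is less than $1$. So $f^2y/(\zeta H)$ is strictly decreasing there, which again contradicts \eqref{sign}.

(iii) Let $\Theta=6\zeta+8\sigma\dot\zeta-(1+y)\gamma$. By \eqref{zeta2} and (i),
\[
\xi\dot\Theta-(2+y)\Theta=2\xi\dot\zeta+2\zeta(y+2\zeta)+\gamma(2y^2+\xi^2\dot\zeta)>0 .
\]
Hence $\Theta(1)<0$, and $\dot\Theta>0$ at any zero of $\Theta$. There can be no last zero, so $\Theta<0$.

(iv) The ratio $y/V$ equals $1$ at $\sigma=0$ and $1/\lambda$ at $\sigma=1$. Suppose it has an interior minimum $c<1/\lambda$. At that point
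\[
\dot y=c\gamma y>0,\qquad \ddot y\ge c\ddot V=\dot y\,(\zeta+\dot y/y),\qquad \mu:=\xi\dot y/y=cf^2=c\lambda-y\in(0,1-y).
\]
Dividing \eqref{y2} by $\dot y$, we find
\[
3+\kappa^2(2-4y+2\mu)\le\frac1c-\frac{1-y^2}{\xi\mu y}\le\frac1c-\kappa^2\,\frac{1+y}y .
\]
On the other hand, \eqref{ric} gives $1/c=1+\kappa^2\big(2\mu+(1-y^2)/y\big)$. Together these yield $2+3\kappa^2(1-y)\le0$, a contradiction.
\end{proof}

We will also use an elementary implication:
\begin{equation}\label{elem}
0<y\le1,\quad0\le z\le\tfrac12+\tfrac y3,\quad(y,z)\ne(1,0)\qquad\Longrightarrow\qquad z<1-(y-z)^2 .
\end{equation}
To see this, let $a=y-z$. If $a<0$, then $z<\frac34$ and $a\ge-\frac12$. If $a\ge0$, then $1-a^2=(1-y+z)(1+a)\ge z$. Equality would require $y=1$ and $za=0$, which the hypotheses exclude.

\begin{Prop}\label{prop:sphere}
For every $\lambda>1$ the profile on $\Sph$ is admissible with $\Lambda=0$, and
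\begin{equation}\label{zbounds}
0\le z\le\tfrac12+\tfrac y3,\qquad a_t^2\le2z .
\end{equation}
Furthermore, $M(s,t)\ge0$ for all $0\le s\le\lambda$ and $t\ge0$.
\end{Prop}

\begin{proof}
By \eqref{za}, $\calL z=(1+y)\sigma\zeta$, where
\[
\calL w:=2\sigma\dot w+(1+2\sigma\zeta)w=\frac{2\sqrt\sigma}\gamma\frac d{d\sigma}\big(\sqrt\sigma\,\gamma w\big).
\]
The second expression shows that $\calL w\ge0$ implies $w\ge0$, for $w\in C^1([0,1])$. Parts (iii) and (ii) of Lemma \ref{lem:ode} give
\[
\calL\Big(\frac{2\sigma\zeta^2}\gamma\Big)=\frac{\sigma\zeta}\gamma(6\zeta+8\sigma\dot\zeta)\le\calL z\le\calL\Big(\frac12+\frac y3\Big).
\]
Therefore $2\sigma\zeta^2/\gamma\le z\le\frac12+\frac y3$.

The function $z_0=(1+y)\sigma\zeta/(1+2\sigma\zeta)$ is nondecreasing by (i) and (ii). So $\calL z_0\ge\calL z$, and $z\le z_0$. Since $2\sigma\dot z=(1+2\sigma\zeta)(z_0-z)$, it follows that $0\le\dot z\le\zeta$. We also have $0\le\dot y\le\zeta$. Hence $|\dot a|\le\zeta$, and
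\[
a_t^2=\frac{4\sigma\dot a^2}\gamma\le\frac{4\sigma\zeta^2}\gamma\le2z .
\]
This proves \eqref{zbounds}. We have $y=1$ only at $\sigma=1$, where $z>0$. Thus \eqref{elem} gives $a_t^2<2(1-a^2)$, and $f$ is admissible.

Finally, $M$ is affine in $s$, and $M(0,t)\ge0$ by \eqref{AB}. Since $z\le\frac56$ and $q\ge p$, formula \eqref{M0} gives $2M_0\ge f^2/6$. By \eqref{zbounds} and (iv), $a\ge\frac{2V}{3\lambda}-\frac12$. Consequently
\[
2M(\lambda,t)=2M_0+aV\ge\frac{\lambda-V}6+\frac{2V^2}{3\lambda}-\frac V2=\frac{(\lambda-2V)^2}{6\lambda}\ge0 .\qedhere
\]
\end{proof}

\subsection{Prolate surfaces, for small $\e$}

\begin{Prop}\label{prop:prolate}
For every prolate surface $\Sigma$ there is $\e_0>0$ such that the profile is admissible for all $\e<\e_0$.
\end{Prop}

\begin{proof}
Here $C$ and $c$ denote positive constants depending only on $\Sigma$.

\smallskip\noindent\emph{Step 1: outside the core.} The function $f$ is a positive solution of $-\Delta f=(V-\kappa^2)f$. So the minimum of $V-\kappa^2$ over the annulus with radii $r/2$ and $r$ is at most the first Dirichlet eigenvalue of that annulus. As $V$ is decreasing, $V(r)\le C/r^2$ on $(0,\ell]$. It follows that
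\[
0\le\e^{-1}-f\le C\e/r^2,\qquad|(bp)'|\le C/(\e r).
\]
The mean value theorem on $[r-\e,r]$ then gives $p\le C/r^2$ for $2\e\le r\le\ell$.

Near the equator we use the derivative of \eqref{ode},
\[
p''+\kappa p'-(2f^2-V+\kappa^2-\kappa')p=2\kappa\kappa'f .
\]
On $[\ell/4,7\ell/4]$ the expression in parentheses lies between $\e^{-2}$ and $3\e^{-2}$, the right side is $O(1/\e)$, and $|p|\le C$. The maximum principle yields $|p|\le C\e$ on $[\ell/2,3\ell/2]$. By the equation and interpolation, $|p'|\le C$ and $|p''|\le C/\e$ there. Since $p(\ell)=0$ and $\kappa$ has a simple zero at $\ell$, we get $y\le C\e$ and $|y'|\le C$ on $[\ell/2,\ell]$.

Thus, for $R$ large and $\e$ small, we have $f\ge1/(2\e)$ and $y\le C\e/r\le\frac12$ on $[R\e,\ell]$. On this interval $0\le(1+y)Z\le\frac34(K_0+2Z)$. By \eqref{zdef} and \eqref{pq} it follows that $0\le z\le\frac34$ and $|a|\le\frac34$. The equation for $a$ in \eqref{za} gives $|a'|\le C/r$ on $[R\e,\ell/2]$. On $[\ell/2,\ell]$ both $Z$ and $z$ are $O(\kappa^2)$, so $z'$ and $a'$ are bounded. Hence $|a_t|\le C/R$, and we fix $R$ so large that $a_t^2\le1-a^2$ on $[R\e,\ell]$.

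\smallskip\noindent\emph{Step 2: the core.} By elliptic estimates and the bound on $V$, the functions $\e f(\e\,\cdot)$ converge smoothly on compact subsets of $[0,\infty)$ to the planar degree-one profile $f_\infty$. Here we use that the planar radial equation has only one positive solution that vanishes at $0$ and tends to $1$ at infinity \cite{HH}.

As functions of $r/\e$, the quantities $y$, $\e^2Z$, $z$ and $a_t$ then converge uniformly on $[0,R]$. For $z$ this follows by dominated convergence in \eqref{zdef}, since $0\le q^2-p^2\le C\lambda/r^2$ beyond $R\e$. For $a_t=\kappa a'/q$ it follows from \eqref{za}.

The limits do not depend on $\Sigma$. Taking $\Sigma=\Sph$, we see that they satisfy \eqref{zbounds}. The identity $(r^3(f_\infty/r)')'=-(1-f_\infty^2)r^2f_\infty$ shows that the limit of $\e^2Z$ is positive, and hence so is that of $z$. By \eqref{elem}, the limits satisfy $a_t^2<2(1-a^2)$ on $[0,R]$.

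\smallskip\noindent\emph{Step 3: conclusion.} For small $\e$ we now have, on all of $[0,\ell]$,
\[
y\le1,\qquad z\le\tfrac9{10},\qquad a_t^2<(2-c)(1-a^2).
\]
Since $y\le1$, we have $\gamma\ge\gamma(\ell)\ge c\e^{-2}$. Since $K_0$ is smooth and even about $0$ and $\ell$,
\[
|K_0'|\le Cbb'\le C\e^2\gamma bb'=C\e^2fq .
\]
So \eqref{adm} holds with $\Lambda=C\e^2$ once $\e$ is small.
\end{proof}

\section{Minimizers and comparison of surfaces}

We begin with the case in which the remainder in Theorem \ref{thm:LB} vanishes.

\begin{Prop}\label{prop:rigid}
Let $f$ be an admissible profile on $\Sigma$. Let $u$ minimize $E(\cdot,S)$ on a conical sphere with $K\ge0$ near the tips. Suppose that $u_k\to u$ in $H^1_{\rm loc}(S\setminus P)$, and that for some $t_k$ and $n_k$ the remainders \eqref{R} of $u_k$ tend to zero in $L^1_{\rm loc}(S\setminus P)$. Then, up to an isometry, $S=\Sigma_\beta$ and $u=e^{i\alpha}fN$ for some $\beta\in(0,1]$ and $\alpha\in\R$.
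\end{Prop}

\begin{proof}
Away from $P$, the field $u$ is smooth and solves $\Delta u+(\lambda-s)u=0$. Pass to a subsequence for which $u_k$, $Du_k$ and the remainders converge almost everywhere. Then $\rho\le f(\ell)$, and we may define $r:S\setminus P\to[0,\ell]$ by $\rho=f(r)$. At almost every point, the radii corresponding to $t_k$ converge to $r$. Hence
\begin{equation}\label{Du}
|Du|^2=p(r)^2+q(r)^2,
\end{equation}
and by continuity this holds on all of $S\setminus P$. At almost every point where $u\ne0$, any limit point $n$ of $n_k$ satisfies
\begin{equation}\label{firstorder}
D_nu=p(r)\,u/\rho,\qquad D_{in}u=q(r)\,iu/\rho .
\end{equation}

By \eqref{Du}, $\rho$ extends continuously to the tips. It vanishes there, as in \cite[Lemma 3.1]{CGSS}. Otherwise $j/s$ would be bounded near a tip, and its integral over $\{|x|=\delta\}$ would tend to zero with $\delta$. But modulo $2\pi$ this integral equals $2\pi(\beta-1)$ plus the flux of $\nabla w$, in the notation of \eqref{tip}. The flux tends to zero, because the circular mean of $w$ is a bounded concave function of $\log\delta$. This contradicts $0<\beta<1$.

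On $\{r=0\}\setminus P$ we have $u=0$ and $Du\ne0$, so this set is null. On $\{r=\ell\}$ we have $\nabla s=0$ and $\Delta s=-2(\lambda-s)s<0$, so this set is locally contained in a smooth curve. Thus $O=\{0<r<\ell\}$ is open and dense.

On $O$ the function $r$ is smooth, and \eqref{firstorder} gives $|\nabla r|=1$ and $j/s=\kappa(r)\,{*dr}$. Comparing the equation $\Delta\rho-\rho|j/s|^2+(\lambda-s)\rho=0$ with \eqref{ode}, we find $\Delta r=\kappa(r)$. Now $r:O\to(0,\ell)$ is a proper submersion. Following its gradient lines, we see that $O$ has finitely many components $O_l$, each isometric to $(0,\ell)\times S^1$ with a metric $dr^2+\beta_l^2b^2d\theta^2$. On $O_l$ we have $j/s=\beta_lb'\,d\theta$, which is the current of $\nabla r$. Hence $u=e^{i\alpha_l}f\nabla r$ there.

As $r\to0$, the level circles in $O_l$ shrink to a point. These points are distinct, since punctured discs are connected. By density they make up $\{r=0\}$, which contains $P$. The field $u$ has degree one around each of them. By the Poincar\'e--Hopf theorem there are exactly two components.

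As $r\to\ell$, the level circles in $O_1$ and $O_2$ converge to two closed geodesics whose union is $\{r=\ell\}$. This set lies locally in a smooth curve, so the geodesics are embedded and are either equal or disjoint. They are equal because $S$ is connected. Thus $S$ consists of two caps glued along their common boundary, and comparing lengths gives $\beta_1=\beta_2$. Continuity of $u$ across the equator completes the proof.
\end{proof}

\begin{Thm}\label{thm:main}
Let $0<\e<1$, and let $f_\e$ be the profile on the unit sphere.
\begin{enumerate}[\quad\rm(a)]
\item If $S$ is a conical sphere with $K\ge1$, then every $u\in H^1(S;TS)$ satisfies
\[
\frac{E_\e(u,S)}{|S|}\ge\frac{E_\e(f_\e N,\Sph)}{4\pi}.
\]
Equality holds if and only if, up to an isometry, $S=\Sph_\beta$ and $u=e^{i\alpha}f_\e N$ for some $\beta\in(0,1]$ and $\alpha\in\R$.
\item On the round sphere and on every spindle, the minimizers of $E_\e$ are exactly the fields $e^{i\alpha}f_\e N$ and their images under isometries. In particular, every minimizer is axially symmetric and has exactly two zeros, which are antipodal and of degree one.
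\end{enumerate}
\end{Thm}

\begin{proof}
By Proposition \ref{prop:sphere}, Theorem \ref{thm:LB} applies with $\Sigma=\Sph$. Since $K_0=1$, we have $F(M)=M-e_*$ for a constant $e_*$, and \eqref{exact} shows that $e_*=E(u_*,\Sph)/4\pi$. The first integrand in \eqref{LB} is therefore
\[
KM-F(M)=e_*+(K-1)M .
\]

We may assume that $s\le\lambda$. Points have zero capacity, so there are cutoffs $0\le\chi_k\le1$ with $\int|\nabla\chi_k|^2\to0$ that vanish on neighborhoods $U_k$ of $P$ and equal $1$ outside neighborhoods shrinking to $P$. Then $\chi_ku\to u$ in $H^1$.

Near a tip write $g=e^{2\varphi}|dx|^2$, where $\varphi$ is superharmonic and tends to $+\infty$. Replace $\varphi$ by $h_k(\varphi)$, where $h_k$ is smooth, concave and nondecreasing, equal to the identity below a large value and constant near $+\infty$. This gives a smooth metric $g_k\le g$ that agrees with $g$ outside $U_k$ and has curvature $K_k\ge0$.

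By mollification and transversality, we approximate $\chi_ku$ on $(S,g_k)$ by smooth fields $u_k$ with nondegenerate zeros and $|u_k|^2\le\lambda$. We do this so closely that $E(u_k,(S,g_k))\to E(u,S)$ and $u_k\to u$ in $H^1_{\rm loc}(S\setminus P)$.

For $s\le\lambda$, the function $M$ is bounded, and it is nonnegative by Proposition \ref{prop:sphere}. So $(K_k-1)M$ is nonnegative outside $U_k$ and bounded below in $U_k$, whose area tends to zero. Theorem \ref{thm:LB} with $\eta=1/k$ now gives
\[
E(u,S)\ge e_*|S|+c\limsup_{k\to\infty}\int_S\calR_k\,dS_{g_k} ,
\]
where $\calR_k$ is the remainder of $u_k$. This proves the inequality.

If equality holds, then $u$ is a minimizer and the remainders tend to zero, so Proposition \ref{prop:rigid} applies. Conversely, the energy of $e^{i\alpha}fN$ on $\Sph_\beta$ and the area of $\Sph_\beta$ are both proportional to $\beta$, so equality holds for these fields. This proves (a), and (b) is the case $S=\Sph_\beta$.
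\end{proof}

\begin{Rem}
The range $\e\ge1$ is trivial. When $K\ge1$, identity \eqref{curl} and a cutoff at the tips give $\int|Du|^2\ge\int|u|^2$, so that $u=0$ is the only minimizer.

The theorem also covers the extrinsic energy on $\Sph\subset\R^3$, in which $Du$ is replaced by the full gradient of the $\R^3$-valued map $u$. Indeed, $|\nabla u|^2=|Du|^2+|u|^2$ for tangent fields, and up to an additive constant this only replaces $\lambda$ by $\lambda-1$ in $E$.
\end{Rem}

We conclude with surfaces of variable curvature.

\begin{Thm}\label{thm:prolate}
Let $\Sigma$ be a prolate surface with profile $f_\e$. There is $\e_0>0$, depending only on $\Sigma$, such that the following hold for $0<\e<\e_0$.
\begin{enumerate}[\quad\rm(a)]
\item Let $S$ be a smooth sphere such that
\[
\int_S\Gamma(K)\,dS\le\int_\Sigma\Gamma(K_0)\,dS\qquad\text{for every convex }\Gamma:\R\to\R .
\]
This holds, for instance, if $K$ and $K_0$ have the same distribution. Then $E_\e(u,S)\ge E_\e(f_\e N,\Sigma)$ for all $u\in H^1(S;TS)$. Equality holds only if, up to an isometry, $S=\Sigma$ and $u=e^{i\alpha}f_\e N$.
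\item For every $\beta\in(0,1]$, the minimizers of $E_\e$ on $\Sigma_\beta$ are exactly the fields $e^{i\alpha}f_\e N$ and their images under isometries.
\end{enumerate}
\end{Thm}

\begin{proof}
Take $\e_0$ from Proposition \ref{prop:prolate}. Let $\bar M$ be the supremum of $|M(s,t)|$ over $0\le s\le\lambda$ and $t\ge0$, and define the convex function
\[
\Gamma(k):=\max_{|M|\le\bar M}\big(F(M)-kM\big).
\]
Since $F$ is concave and $F'(M_0)=K_0$, we have $\Gamma(K_0)=F(M_0)-K_0M_0$. By \eqref{exact}, $E(u_*,\Sigma)=-\int_\Sigma\Gamma(K_0)\,dS$. Truncating and approximating $u$ as before, we obtain from Theorem \ref{thm:LB}
\[
E(u,S)-c\limsup_{k\to\infty}\int_S\calR_k\,dS\ \ge\ -\int_S\Gamma(K)\,dS\ \ge\ E(u_*,\Sigma).
\]
In the case of equality Proposition \ref{prop:rigid} applies, and $\beta=1$ because $S$ is smooth. This proves (a), and also (b) for $\beta=1$.

For $\beta<1$, write a field on $\Sigma_\beta$ as $wN$, with $w=\sum_kw_k(r)e^{ik\theta}$. Then
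\[
\frac1\beta E(wN,\Sigma_\beta)=E(wN,\Sigma)+\pi\sum_k\int_0^{2\ell}\Big[\Big(b'+\frac k\beta\Big)^2-(b'+k)^2\Big]\frac{|w_k|^2}b\,dr .
\]
Since $|b'|\le1$, the bracket is positive for $k\ne0$, and it vanishes for $k=0$. So $fN$ is a minimizer on $\Sigma_\beta$, and every minimizer has $w=w(r)$. Replacing $w$ by $|w|$ does not increase the energy. The uniqueness of the profile then gives $|w|=f$, and the phase of $w$ must be constant.
\end{proof}

\end{document}
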